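\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{THM}{Theorem}[section]
\newtheorem{LEM}[THM]{Lemma}
\newtheorem{prop}[THM]{Proposition}
\newtheorem{cor}[THM]{Corollary}
\newtheorem{que}{Question}
\theoremstyle{definition}
\newtheorem{defn}[THM]{Definition}
\newtheorem{cons}[THM]{Construction}
\newtheorem{assume}[THM]{Assumption}
\theoremstyle{remark}
\newtheorem{rmk}[THM]{\textbf{Remark}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\w}{\widetilde}
\DeclareMathOperator{\core}{core}
\DeclareMathOperator{\Hess}{Hess}

\begin{document}

\title[Peano curves and Anosov flows in dimension five]{A group invariant Peano curve in the $3$-sphere and Anosov flows in dimension five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
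We construct a closed nonpositively curved $4$-manifold whose fundamental group is hyperbolic and acts on a circle which maps equivariantly onto the $3$-sphere at infinity. From this action we reconstruct a smooth codimension one Anosov flow on a closed $5$-manifold with no global cross section. Hence Verjovsky's conjecture, recently disproved in dimension four by Fenley, Mann and Potrie, is also false in dimension five. The main tool is a combination theorem for group invariant Peano curves.
\end{abstract}

\maketitle

\section{Introduction}

An action on a circle at infinity can carry enough information to rebuild a manifold together with a flow. For pseudo-Anosov flows in dimension three, Baik--Wu--Zhao \cite{BWZ} carried out such a reconstruction from the action on the ideal boundary of the orbit space; see also \cite{BFM, MT}. One of the situations they consider is that of a circle which maps equivariantly onto the boundary of the group. The first such sphere-filling curves were found by Cannon--Thurston \cite{CT} for fibered hyperbolic $3$-manifolds. Further examples come from quasigeodesic flows \cite{Fen12, Fen16, Fra} and from Anosov foliations \cite{Buc}. All of these fill a $2$-sphere. In this paper we take both the curves and the reconstruction one dimension higher.

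We fix some conventions. Hyperbolic groups are torsion-free and non-elementary. Circles are oriented, and actions on them preserve the orientation. A \emph{Peano curve} for a hyperbolic group $G$ is an action of $G$ on a circle $S$, together with a continuous equivariant map $e\colon S\to\partial G$ which is not constant on any interval. Such a map is onto, since $G$ acts minimally on $\partial G$.

An Anosov flow has \emph{codimension one} if its strong unstable bundle, or its strong stable bundle, is a line bundle. Verjovsky's conjecture \cite{Ver, Ghy} asserts that every such flow on a closed manifold of dimension at least four has a global cross section. It would then be orbit equivalent to the suspension of a toral automorphism. Fenley--Mann--Potrie \cite{FMP} discovered that a Peano curve for a closed hyperbolic $3$-manifold group produces a counterexample, on a circle bundle over that manifold. Their examples have dimension four. To go further in the same way, one needs a Peano curve in a sphere of dimension at least three. This raises the following question.

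\begin{que}\label{que:main}
Is there a hyperbolic group with boundary $S^{n}$, $n\geqslant3$, which has a Peano curve? Does Verjovsky's conjecture fail in any dimension greater than four?
\end{que}

By Mitra's theorem \cite{Mit}, a surface bundle over a surface with hyperbolic fundamental group would answer the first part. Atoroidal bundles exist \cite{KL}, but we are not aware of one that is known to have a hyperbolic group. We answer both parts by a different construction.

\begin{THM}\label{thm:curve}
There is a closed orientable Riemannian $4$-manifold $M$ of nonpositive curvature such that $G=\pi_1(M)$ is hyperbolic and has a Peano curve
\[e\colon S^1\longrightarrow\partial G\cong S^3 .\]
The action on $S^1$ is minimal and $e$ is finite-to-one.
\end{THM}

\begin{THM}\label{thm:flow}
Let $M$ be a closed Riemannian manifold of nonpositive curvature. Suppose that $G=\pi_1(M)$ is hyperbolic and has a Peano curve $e\colon S\to\partial G$. Then the circle bundle $N=(\w M\times S)/G$ has a smooth structure and a $C^\infty$ Anosov flow with one-dimensional strong unstable bundle. This flow has no global cross section.
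\end{THM}

\begin{cor}\label{cor:main}
There is a $C^\infty$ codimension one Anosov flow on a closed $5$-manifold which is not orbit equivalent to a suspension. Thus Verjovsky's conjecture is false in dimension five.
\end{cor}

\begin{rmk}
The idea behind Theorem \ref{thm:flow} is to flow in the leaf $\w M\times\{z\}$ towards $e(z)$, and it is due to \cite{FMP}. What we add is that the curvature may vanish. This is needed because the manifold of Theorem \ref{thm:curve} contains flat strips, so that its geodesic flow is not Anosov. We do not obtain flows in dimension six or more; see Section \ref{sec:questions}.
\end{rmk}

\subsection{Construction of the curve}
Say that a Peano curve of a subgroup is \emph{inscribed} in a Peano curve of the group if the second is obtained from the first by inserting closed loops (Definition \ref{def:inscribed}). If one curve is inscribed in two others, then the two families of loops can be inserted together. This leads to a combination theorem, Theorem \ref{thm:glue}, for graphs of groups whose edge curves are inscribed in the vertex curves. As in the construction of universal circles \cite{CD}, the circle is assembled from monotone maps.

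We start from the Cannon--Thurston curve of a fibered $3$-manifold $X$ tiled by right-angled dodecahedra. The fibration is found by the method of Jankiewicz--Norin--Wise \cite{JNW}. It has the property that the round circle at infinity of every wall of the tiling is inscribed in the curve. A \emph{book} is a double cover of $X\times[-1,1]$ branched along disjoint walls at level $0$. The combination theorem gives a Peano curve for each book, in which the Cannon--Thurston curves of the four boundary components are inscribed. We obtain $M$ by gluing books along their boundaries, and we then apply the combination theorem a second time.

The use of branching to destroy flat planes goes back to Gromov \cite[\S4.4]{Gro}. In our situation a flat plane can also fold back along the branch locus. We avoid this by choosing the books at random.

\subsection{Organization of the paper}
Section \ref{sec:prelim} contains general facts on Peano curves. In Section \ref{sec:glue} we prove the combination theorem. In Section \ref{sec:three} we construct $X$, and in Section \ref{sec:four} we construct $M$ and prove Theorem \ref{thm:curve}. In Section \ref{sec:flow}, which depends only on Section \ref{sec:prelim}, we prove Theorem \ref{thm:flow}. Section \ref{sec:questions} lists some questions.

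\section{Preliminary}\label{sec:prelim}

\subsection{Peano curves}
Let $G$ be a hyperbolic group. We use the following standard facts \cite{Gro, BH}. Each $g\neq1$ has two fixed points $g^\pm\in\partial G$, and the stabilizer of a point of $\partial G$ is cyclic. Let $K<G$ be quasiconvex, with limit set $\Lambda K=\partial K$. Then $g^+\in\Lambda K$ if and only if a nontrivial power of $g$ lies in $K$. For each $r>0$, only finitely many cosets $gK$ satisfy $\operatorname{diam}(g\Lambda K)\geqslant r$. Finally, each $\xi\in\Lambda K$ is \emph{conical}: there are $g_n\in K$ and $a\neq b$ such that $g_n\xi\to a$, while $g_n\eta\to b$ for every $\eta\in\partial G-\{\xi\}$.

Part (a) of the next lemma is close to the finiteness results of \cite{BHLM}.

\begin{LEM}\label{lem:basic}
Let $e\colon S\to\partial G$ be a Peano curve.
\begin{enumerate}[(a)]
\item The fibers of $e$ are finite.
\item Let $K<G$ be quasiconvex, and let $I$ belong to a $K$-invariant family of pairwise disjoint nondegenerate intervals. If $e(I)$ meets $\Lambda K$, then the stabilizer of $I$ in $K$ is generated by some $g\neq1$, and $e(I)\cap\Lambda K\subseteq\{g^\pm\}$.
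\item The action of $G$ on $S$ is minimal.
\end{enumerate}
\end{LEM}

\begin{proof}
Let $\xi\in\Lambda K$, with a conical sequence $g_n\in K$. If $J$ is a nondegenerate interval and $\xi\in e(J)$, then $e(J)$ contains a second point. So $\liminf\operatorname{diam}e(g_nJ)\geqslant d(a,b)$. By uniform continuity, $g_nJ$ eventually has length at least $r$, where $r>0$ does not depend on $J$. Taking $K=G$, and disjoint intervals $J$ about points of $e^{-1}(\xi)$, we get (a).

For (b), take $\xi\in e(I)\cap\Lambda K$. Only finitely many members of the family have length at least $r$, so after passing to a subsequence all $g_nI$ are equal. The elements $g_1^{-1}g_n$ then stabilize $I$. This stabilizer fixes the image of an endpoint of $I$, so it is infinite cyclic, say generated by $g$. The convergence property of $g_1^{-1}g_n$ forces $\xi\in\{g^\pm\}$.

If there were a nonempty proper closed invariant set, (b) with $K=G$ would show that $e$ is constant on its complementary intervals. This proves (c).
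\end{proof}

For $g\neq1$, the finite set $e^{-1}\{g^\pm\}$ is exactly the set of periodic points of $g$ in $S$. We call its complementary intervals the \emph{$g$-arcs} of $S$. Each $g$-arc has an \emph{initial label} and a \emph{terminal label} in $\{g^\pm\}$, namely the images of its two endpoints.

\subsection{Inscribed curves}
A map of circles is \emph{monotone} if it is continuous, has degree one and has connected fibers. Its \emph{core} is the set of points where it is not locally constant. If $D$ is a dense set of values whose fibers are single points, then the core is the closure of the preimage of $D$.

\begin{defn}\label{def:inscribed}
Let $K<G$ be quasiconvex. A Peano curve $e'\colon S'\to\Lambda K$ for $K$ is \emph{inscribed} in a Peano curve $e\colon S\to\partial G$ if there is a $K$-equivariant monotone map $m\colon S\to S'$ with $e=e'\circ m$ on $\core(m)$. We call $m$ an \emph{inscription}, and we call its nondegenerate fibers \emph{loops}.
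\end{defn}

The two endpoints of a loop lie in the core, so they have the same image under $e$.

\begin{LEM}\label{lem:loops}
Let $m\colon S\to S'$ be an inscription.
\begin{enumerate}[(a)]
\item Each loop $I$ is preserved by some $g\in K-\{1\}$, and $e(I)\cap\Lambda K\subseteq\{g^\pm\}$.
\item Let $g\in K-\{1\}$. The preimage of a $g$-arc of $S'$ is a $g$-arc of $S$ with the same labels. Every other $g$-arc of $S$ lies in a loop over a periodic point of $g$.
\end{enumerate}
\end{LEM}

\begin{proof}
Part (a) follows from Lemma \ref{lem:basic} (b). For (b), note that $m$ sends periodic points to periodic points. Conversely, the endpoints of the fiber over a periodic point are periodic and lie in the core.
\end{proof}

\subsection{Fibered $3$-manifolds}\label{subsec:CT}
Let $X=\HH^3/\Gamma$ be a closed orientable manifold which fibers over the circle. The group $\Gamma$ acts on the boundary circle $S$ of the fiber group. The Euler class of this action is, up to sign, the Euler class of the plane field tangent to the fibers \cite{CD}. By \cite{CT}, there is a Peano curve $e\colon S\to\partial\HH^3$, and it identifies the two endpoints of each leaf of the stable and unstable laminations of the monodromy.

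These two laminations have no common endpoint, and their complementary regions are finite ideal polygons. A point of $S$ which is not an endpoint of such a lamination is enclosed by arbitrarily short leaves of it (the rainbow lemma of \cite{Baik}). Hence the curve has the following property.
\begin{enumerate}
\item[(R)] Arbitrarily close to any $p\in S$ there are two points, one on each side of $p$, with the same image under $e$.
\end{enumerate}

We also use Matsumoto's theorem \cite{Mat}. If the group of a closed orientable hyperbolic surface $\Sigma$ acts on a circle with Euler number $\pm\chi(\Sigma)$, then there is an equivariant monotone map from this circle to $\partial\w\Sigma$, suitably oriented.

\section{Gluing Peano curves along a tree}\label{sec:glue}

\begin{assume}\label{assume:tree}
A hyperbolic group $G$ acts cocompactly and without inversions on a tree $T$, with quasiconvex vertex and edge stabilizers. Each vertex or edge $\sigma$ carries a Peano curve $e_\sigma\colon S_\sigma\to\Lambda G_\sigma$ for its stabilizer. Whenever $v$ is an endpoint of an edge $\epsilon$:
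\begin{enumerate}[(1)]
\item an inscription $m_{v\epsilon}\colon S_v\to S_\epsilon$ is given;
\item any element of $G_v$ with a nontrivial power in $G_\epsilon$ lies in $G_\epsilon$.
\end{enumerate}
The whole system of curves and inscriptions is $G$-equivariant.
\end{assume}

\begin{THM}\label{thm:glue}
Under Assumption \ref{assume:tree}, $G$ has a Peano curve in which all the vertex curves are inscribed.
\end{THM}

Loops coming from different vertices may have to be inserted at the same place. We first fix the order in which this is done.

\subsection{Schedules}
For $g\neq1$, let $T_g$ be the possibly empty subtree fixed by $g$. By (2), it is unchanged when $g$ is replaced by a nontrivial power. So $\sigma$ lies in $T_g$ if and only if $\Lambda G_\sigma$ contains one of the points $g^\pm$, and then it contains both. In particular $T_g$ is finite.

Take the $g$-arcs of all the circles $S_\sigma$ with $\sigma$ in $T_g$. Identify each $g$-arc of an edge circle with its preimages in the two adjacent vertex circles, using Lemma \ref{lem:loops} (b). This gives a finite set $\A_g$, whose elements have well-defined labels. For a subtree $A\subseteq T$, let $\A_g(A)$ be the set of elements represented in $A\cap T_g$. These objects depend only on the maximal cyclic subgroup containing $g$.

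\begin{defn}
A \emph{schedule} is a $G$-invariant choice of a cyclic order on each $\A_g$ such that:
\begin{enumerate}[(S1)]
\item on $\A_g(v)$ it is the order given by $S_v$, for each vertex $v\in T_g$;
\item for each subtree $A$, the terminal label of each element of $\A_g(A)$ is the initial label of the next element of $\A_g(A)$.
\end{enumerate}
\end{defn}

\begin{LEM}\label{lem:schedule}
A schedule exists.
\end{LEM}

\begin{proof}
Fix a generator $g$ of one maximal cyclic subgroup in each conjugacy class. Build $T_g$ by adding one vertex $w$ at a time, attached along an edge $\epsilon$. The new elements of $\A_g$ fill the loops of $m_{w\epsilon}$ over periodic points $x$ of $g$. Insert those which lie over $x$ as one block, in their own order, immediately before the $g$-arc of $S_\epsilon$ that starts at $x$.

This preserves (S1). Each block begins and ends with the label $e_\epsilon(x)$, so (S2) is preserved for every subtree. The resulting order is invariant under $g$, which fixes $T_g$ pointwise. Since $\langle g\rangle$ is its own normalizer, we can extend these choices equivariantly.
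\end{proof}

\subsection{Circuits on finite subtrees}
From now on we fix a schedule.

\begin{defn}
A \emph{circuit} on a finite subtree $A$ is an oriented circle $S_A\subseteq\prod_{v\in A}S_v$ with the following properties.
\begin{enumerate}[(C1)]
\item The projections $p_v\colon S_A\to S_v$ are monotone, and $m_{v\epsilon}p_v=m_{w\epsilon}p_w$ for each edge $\epsilon=[v,w]$ of $A$.
\item For each $g\neq1$, the open intervals $\hat\alpha=p_v^{-1}(\alpha)$, where $\alpha\in\A_g(A)$, are pairwise disjoint and appear in the scheduled order.
\end{enumerate}
\end{defn}

In (C2), $v$ is any vertex of $A$ at which $\alpha$ is represented. By (C1), the choice does not matter. The projection of a circuit to a smaller subtree is again a circuit. Since no interval is collapsed by all the $p_v$, their cores cover $S_A$.

\begin{LEM}\label{lem:circuit}
Each finite subtree $A$ has exactly one circuit. Moreover:
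\begin{enumerate}[(a)]
\item there is a continuous map $e_A\colon S_A\to\partial G$ which equals $e_vp_v$ on $\core(p_v)$ for every $v\in A$;
\item if $A$ meets $T_g$, then the intervals $\hat\alpha$, $\alpha\in\A_g(A)$, cover all but finitely many points of $S_A$.
\end{enumerate}
\end{LEM}

\begin{proof}
Call the finitely many points in (b) the \emph{$g$-junctions}. By (a), the value of $e_A$ at a $g$-junction is the adjacent label of each of the two arcs which meet there.

We use induction on the number of vertices, the case of one vertex being trivial. Let $w$ be a vertex of valence one in $A$, let $\epsilon$ be its edge, and let $B$ be the remaining subtree. Write $q\colon S_B\to S_\epsilon$ and $m\colon S_w\to S_\epsilon$ for the two monotone maps.

\emph{Existence and uniqueness.} A circuit on $A$ is a circle in $S_B\times S_w$. Over each $x\in S_\epsilon$, it crosses the possibly degenerate rectangle $q^{-1}(x)\times m^{-1}(x)$ along a monotone arc from the initial corner to the terminal corner. Conversely, every choice of such arcs gives a circle satisfying (C1).

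There is no choice to make unless $m^{-1}(x)$ is a loop. In that case $x$ is fixed by some $g\in G_\epsilon-\{1\}$, by Lemma \ref{lem:loops}. The maximal cyclic subgroup containing $g$ is the stabilizer of $e_\epsilon(x)$, so it is determined by $x$. Up to finite sets, $m^{-1}(x)$ is a union of elements of $\A_g(A)-\A_g(B)$, and by (b) the fiber $q^{-1}(x)$ is a union of elements of $\A_g(B)$. So (C2) forces our arc to be the staircase which runs through these elements one at a time, in the scheduled order. This staircase is monotone by (S1) and by (C2) for $B$.

With these choices (C2) holds whenever $\epsilon$ lies in $T_g$. For any other $g$, the tree $A\cap T_g$ is contained in $B$ or equals $\{w\}$, and there is nothing new to check.

\emph{Part (a).} The circle $S_A$ is obtained from $S_B$ by inserting countably many intervals of $S_w$ with disjoint interiors. Each is inserted at a $g$-junction, for some $g$ fixing $\epsilon$. By (S2), the value of $e_w$ at both of its ends is the value of $e_B$ at that junction. Define $e_A$ to be $e_w$ on the inserted intervals and $e_B$ elsewhere. The diameters of the images of these intervals tend to zero, so $e_A$ is continuous.

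The required identity is clear for $v\in B$. For $v=w$, it holds on the inserted intervals. It also holds over each $x\in S_\epsilon$ whose rectangle is a point, since there both sides equal $e_\epsilon(x)$. These two kinds of points are dense in $\core(p_w)$.

\emph{Part (b).} The tree $A$ has at least two vertices of valence one. By uniqueness, we may therefore choose $w$ so that $B$ still meets $T_g$. Suppose that an interval is inserted at a $g$-junction of $S_B$. This point is also an $h$-junction, where $h$ fixes $\epsilon$ and the interval is a union of $h$-arcs up to a finite set. Its image under $e_B$ is fixed by both $g$ and $h$. Hence $g$ and $h$ lie in the same maximal cyclic subgroup, and these $h$-arcs are elements of $\A_g(A)$. All other inserted intervals lie inside some $\hat\alpha$ with $\alpha\in\A_g(B)$. This proves (b).
\end{proof}

\subsection{Passing to the limit}
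For any subtree $A$, let $S_A$ be the inverse limit of the circuits on its finite subtrees. It is a circle, being a countable inverse limit of circles under monotone maps. By uniqueness of circuits, $G$ acts on $S_T$. Theorem \ref{thm:glue} follows from Lemma \ref{lem:schedule} and the next proposition.

\begin{prop}\label{prop:limit}
For every subtree $A$ there is a unique continuous map $e_A\colon S_A\to\partial G$ which equals $e_vp_v$ on $\core(p_v)$ for all $v\in A$. The map $e_T$ is a Peano curve for $G$. The projection $p\colon S_T\to S_A$ is monotone, and $e_T=e_Ap$ on $\core(p)$.
\end{prop}

\begin{proof}
Fix a base vertex in $A$. For an edge $\epsilon$, let $\Lambda_\epsilon$ be the union of the limit sets of the vertex groups beyond $\epsilon$. Any geodesic ray from $1\in G$ to $\Lambda_\epsilon$ passes uniformly close to the coset which represents $\epsilon$. These cosets are uniformly quasiconvex, and only finitely many of them meet a given ball. So for each $r>0$, only finitely many $\Lambda_\epsilon$ have diameter at least $r$.

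Let $B\subseteq C$ be finite subtrees of $A$ containing the base vertex, and let $z\in S_C$. We use the same letter for the projections of $z$. Choose $v\in C$ with $z\in\core(p_v)$, and let $B'$ be the union of $B$ with the path from $B$ to $v$. Then $e_C(z)=e_vp_v(z)=e_{B'}(z)$. Add the vertices of this path to $B$ one at a time. By the proof of Lemma \ref{lem:circuit} (a), at each step the value at $z$ either stays the same or moves within the limit set of the new vertex group. Hence $e_B(z)$ and $e_C(z)$ are equal, or they both lie in $\Lambda_\epsilon$, where $\epsilon$ is the first edge of the path.

It follows that the maps $e_B$ converge uniformly on $S_A$ as $B$ exhausts $A$. The limit $e_A$ has the stated values on the cores. The union of these cores is dense, which gives uniqueness, and also the equivariance of $e_T$. On any interval of $S_T$ some $p_v$ is nonconstant. As $e_v$ has finite fibers, $e_T$ is nonconstant there too. Finally, $\core(p)$ is the closure of the union of the cores of the maps $S_T\to S_v$ with $v\in A$, and on each of these $e_T=e_Ap$.
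\end{proof}

\section{A fibered $3$-manifold with many inscribed circles}\label{sec:three}

Let $P\subset\HH^3$ be the right-angled regular dodecahedron and let $W$ be its reflection group. The translates of $P$ are called \emph{chambers}, and the planes of reflection are called \emph{walls}.

\subsection{Co-orienting the walls}
The next lemma is an instance of the legal systems of \cite{JNW}. We give an explicit one.

\begin{LEM}\label{lem:legal}
The walls can be co-oriented, invariantly under a finite index subgroup of $W$, so that in each chamber the outward faces form a disk and the inward faces form a disk.
\end{LEM}

\begin{proof}
Label the faces of $P$ by triples $(i,a,b)$, where $i\in\Z/3$ and $a,b\in\{\pm1\}$, so that the five neighbors of $(i,a,b)$ are
\[(i,a,-b),\qquad (i-1,b,\pm1),\qquad (i+1,\pm1,a).\]
Explicitly, for $i=0,1,2$ the face points in the direction $(a\tau,0,b)$, $(b,a\tau,0)$, $(0,b,a\tau)$ respectively, where $\tau$ is the golden ratio.

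A \emph{state} is a triple of maps $f_i\colon\{\pm1\}\to\{\pm1\}$, an even number of which are bijections. Its outward faces are the six faces $(i,f_i(b),b)$. The outward face indexed by $(i,b)$ is adjacent to the outward face indexed by $(i+1,f_i(b))$. At least one $f_i$ is constant, so following these adjacencies leads from every outward face to one and the same face. Thus the union of the outward faces is connected. The inward faces are the outward faces of the state $(-f_i)$, so their union is connected too. Hence both unions are disks.

To the face $(i,a,b)$ associate the move which changes the signs of $f_i(b)$ and $f_{i+1}(-a)$. It takes states to states. It reverses the face $(i,a,b)$ and reverses none of its neighbors. The moves are commuting involutions, so they define an action of $W$ on the states. Give $P$ any state, and pass from each chamber to the next by the move of their common face. The resulting co-orientations agree along each wall, and they are invariant under the kernel of the action.
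\end{proof}

\subsection{The manifold $X$}
By residual finiteness, $W$ has a torsion-free normal subgroup $W_0$ of finite index with the following properties. It preserves the orientation of $\HH^3$ and the co-orientations of the walls. Moreover, the reflections in two distinct walls at distance at most $10\operatorname{diam}P$ have distinct images in $W/W_0$. Call the image of a reflection the \emph{color} of its wall, and number the colors $1,\dots,k$. Let $\Gamma$ be the kernel of $W_0\to H_1(W_0;\Z/2)$, and put $X=\HH^3/\Gamma$.

The walls of color $j$ project to an embedded totally geodesic surface $\Sigma_j\subset X$, possibly disconnected. It is null-homologous mod $2$. So we can write
\[X=X_j^+\cup X_j^-,\qquad X_j^+\cap X_j^-=\partial X_j^\pm=\Sigma_j .\]
These signs are unrelated to the co-orientations. A geodesic segment longer than $\operatorname{diam}P$ crosses some wall transversely, and intersecting walls are orthogonal. Therefore:
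\begin{enumerate}
\item[(F)] Every geodesic of $\HH^3$ crosses walls of at least five colors transversely, and it is contained in at most two walls.
\end{enumerate}

\begin{prop}\label{prop:three}
The group $\Gamma$ has a Peano curve $e\colon S\to\partial\HH^3$ with a $\Gamma$-equivariant family of inscriptions $m_\Pi\colon S\to\partial\Pi$, one for each wall $\Pi$. Here $\partial\Pi$ is a Peano curve for the stabilizer of $\Pi$ via the identity map. The image of each loop of $m_\Pi$ lies in one of the two closed disks bounded by $\partial\Pi$.
\end{prop}

\begin{proof}
Choose a vector field near $\bigcup\Sigma_j$ which is positively transverse to all the walls. By Lemma \ref{lem:legal}, each chamber is a ball with a single suture, that is, a product $D^2\times[0,1]$. So the field extends over each chamber in such a way that every orbit runs from the inward disk to the outward disk. The oriented cut-and-paste sum of the $\Sigma_j$ is then a global cross section. Thus $X$ fibers over the circle, and a single vector field is transverse both to the fibers and to all the walls. Let $e$ be the Cannon--Thurston curve of this fibration.

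The Euler class of the action on $S$ is, up to sign, that of the normal bundle of the field. It therefore evaluates to $\pm\chi(\Sigma)$ on each component $\Sigma$ of each $\Sigma_j$. Matsumoto's theorem provides the monotone maps $m_\Pi$.

Let $K$ be the stabilizer of $\Pi$ in $\Gamma$. The set where $e=m_\Pi$ is closed and $K$-invariant. It is nonempty: given $g\in K-\{1\}$, choose $z$ with $e(z)\neq g^-$ and $m_\Pi(z)\neq g^-$; then both maps take the value $g^+$ at any accumulation point of $g^nz$ as $n\to+\infty$. By minimality, this set maps onto $\partial\Pi$. So it contains all the one-point fibers of $m_\Pi$, and hence the core. Thus $m_\Pi$ is an inscription.

Let $I$ be a loop, preserved by $g\neq1$. By Lemma \ref{lem:loops} (a), the image of each $g$-arc in $I$ misses $\partial\Pi$, so it lies in one of the two open disks. By Property (R), the images of two consecutive $g$-arcs intersect. Hence all of them lie in the same disk.
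\end{proof}

\section{The construction in dimension four}\label{sec:four}

\subsection{Books}

\begin{cons}\label{cons:book}
Take two copies of $X\times[-1,1]$, slit both along $X_j^+\times\{0\}$, and reglue them crosswise. The result is the \emph{book} $B_j$ of color $j$. It is a double cover of $X\times[-1,1]$ branched along $\Sigma_j\times\{0\}$.
\end{cons}

The book retracts onto its \emph{spine}, the set at level $0$. The spine consists of two copies of $X_j^+$ and two copies of $X_j^-$, all glued along $\Sigma_j$. The boundary of $B_j$ consists of four copies of $X$, which we call \emph{slots}. Each slot retracts onto the union of one copy of $X_j^+$ and one copy of $X_j^-$. An ordered pair of distinct slots is a \emph{turn}. Its \emph{kind} is $+$, $-$ or $0$, according to whether the two slots share a copy of $X_j^+$, a copy of $X_j^-$, or only $\Sigma_j$. Each slot begins exactly one turn of each kind. The kinds do not depend on $j$.

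The spine is locally CAT$(-1)$, and the slots, the copies of $X_j^\pm$ and the surface $\Sigma_j$ embed in it as locally convex subsets. So $\pi_1(B_j)$ is hyperbolic. The fundamental group of a component of any one of these subsets is quasiconvex and malnormal in it, and in particular closed under taking roots.

\begin{prop}\label{prop:book}
The group $\pi_1(B_j)$ has a Peano curve in which the curve $e\colon S\to\partial\Gamma$ of each of the four slots is inscribed.
\end{prop}

\begin{proof}
We first describe $S$ itself by gluing along a tree. The walls of color $j$ cut $\HH^3$ into \emph{pages}. Let $T$ be the bipartite incidence tree of these walls and pages. To a wall $\Pi$, and to each edge at $\Pi$, assign the circle $\partial\Pi$.

For a page $R$, call a loop of $m_\Pi$ \emph{outer} if $\Pi\subset\partial R$ and the image of the loop lies on the side of $\Pi$ away from $R$. Distinct boundary walls of $R$ cut off disjoint closed disks, so the outer loops are pairwise disjoint. Collapse each of them to a point to get a circle $S_R$. Outside the interiors of the outer loops, $e$ takes values in the limit set of $R$. It induces a continuous finite-to-one map $e_R$ from $S_R$ to this limit set, so $e_R$ is a Peano curve for the stabilizer of $R$. If $\Pi\subset\partial R$, then the outer loops of the other walls miss $\core(m_\Pi)$. So $m_\Pi$ factors through an inscription $S_R\to\partial\Pi$. Assumption \ref{assume:tree} now holds for the action of $\Gamma$ on $T$.

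A nonempty tree $T_g$ is either a single page, or a wall $\Pi$ together with its two pages. In the second case $\A_g$ is the set of $g$-arcs of $S$. Indeed, two of these map onto the $g$-arcs of $\partial\Pi$. The others lie in the at most two loops over $g^\pm$, and by Proposition \ref{prop:three} each such loop survives in exactly one of the two pages. The order in $S$ is therefore a schedule. For this schedule, the image of $S$ in the product over any finite subtree is a circuit. We obtain an equivariant monotone map $S\to S_T$. Its core is closed and invariant, so it is a homeomorphism by Lemma \ref{lem:basic} (c). It identifies $e$ with $e_T$, since the two maps agree on the dense union of the sets $\core(m_\Pi)$.

Now let $\widehat T$ be the tree of walls and pages in the universal cover of the spine. Here each wall has four pages. The projection to $X$ maps $\widehat T$ to $T$ and is an isomorphism on each vertex and edge stabilizer. Pull back the curves and the inscriptions. If $g$ fixes a wall of $\widehat T$, order $\A_g$ as follows. Take the order in $S$, and replace each loop over $g^\pm$ by two consecutive copies of it. Put the copy belonging to the first copy of $X_j^\pm$ before the copy belonging to the second. This rule is invariant and satisfies (S1). It satisfies (S2), since passing to a subtree deletes whole loops. By Proposition \ref{prop:limit}, we get a Peano curve on $S_{\widehat T}$.

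The universal cover of a slot corresponds to a subtree $A\subset\widehat T$ which maps isomorphically to $T$. The schedule induced on $A$ is the one we chose for $T$. Hence $(S_A,e_A)=(S,e)$, and the projection $S_{\widehat T}\to S_A$ is the required inscription.
\end{proof}

\subsection{Gluing the books}

\begin{cons}\label{cons:M}
Let $\mathcal G$ be a finite connected $4$-regular graph, oriented so that each vertex has two incoming and two outgoing edges. Give each vertex a color, and place there a book of that color. Assign the two lower slots to the incoming edges and the two upper slots to the outgoing edges. Along each edge, glue the two slots by the identity map of $X$. Call the result $M$.
\end{cons}

This is a closed orientable $4$-manifold with a projection to $X$. The product metric on $X\times[-1,1]$ gives it a locally CAT$(0)$ metric, with cone angle $4\pi$ along disjoint totally geodesic surfaces \cite[\S4.4]{Gro}.

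\begin{LEM}\label{lem:npc}
$M$ admits a smooth Riemannian metric of nonpositive curvature.
\end{LEM}

\begin{proof}
We first give $X$ a nonpositively curved metric in which each $\Sigma_j$ has a product collar. Take $c>0$ small. Let $\alpha\geqslant0$ be a smooth convex function on $[0,\infty)$ with $\alpha=0$ on $[0,c]$ and $\alpha(s)=s-2c$ for $s\geqslant3c$. Near the intersection of $l$ faces, the hyperboloid model presents $P$ as
\[\{(u,y)\in[0,\infty)^l\times\R^{3-l,1}\mid y_0=(1+|y'|^2+\textstyle\sum u_i^2)^{1/2}\},\]
where $y=(y',y_0)$ and $y_0$ is the time coordinate. Replace it by the hypersurface
\[\{(s,y)\in[0,\infty)^l\times\R^{3-l,1}\mid y_0=(1+|y'|^2+\textstyle\sum\alpha(s_i)^2)^{1/2}\}.\]
This is the graph of a convex function with gradient of norm less than one. So it is spacelike, and its curvature is nonpositive by the Gauss equation. Where $s_i\geqslant3c$, it is a translate of the corresponding model for the other $l-1$ faces, so these models fit together on $P$. Where $s_i\leqslant c$, the metric splits off the factor $ds_i^2$. Reflecting in the faces gives the desired metric on $X$.

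With this metric, a neighborhood of the branch locus of $B_j$ is the product of $\Sigma_j$ and a flat cone of angle $4\pi$. Replace the tip of the cone by a disk with metric $dr^2+\sigma(r)^2d\theta^2$. Here $\sigma$ is smooth and convex, equals $r$ near $0$, and has slope $2$ near the boundary. The product is still nonpositively curved.
\end{proof}

We now choose the colors. The \emph{type} of a geodesic $\gamma\subset\HH^3$ is the vector $t\in\{+,-,0,\times\}^k$ defined as follows. We put $t_j=\times$ if $\gamma$ crosses a wall of color $j$, and $t_j=0$ if it lies in one. Otherwise $\gamma$ projects into the interior of $X_j^+$ or of $X_j^-$, and $t_j$ is the corresponding sign. A turn in a book of color $j$ \emph{admits} $t$ if $t_j=0$, or if $t_j$ is a sign equal to the kind of the turn. A \emph{path of length $L$} is a sequence of $L$ turns in which the second slot of each turn is glued to the first slot of the next.

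\begin{LEM}\label{lem:random}
For some $L$, some $\mathcal G$ and some choice of colors, no type of a geodesic is admitted by all the turns of a path of length $L$.
\end{LEM}

\begin{proof}
Take $\mathcal G$ of girth greater than $L$, and color its vertices independently and uniformly. For each type $t$ of a geodesic and each path of length $L$, consider the event that all turns of the path admit $t$. It depends on the colors of $L$ distinct vertices.

Let $n_*$ be the number of entries of $t$ equal to $*$. By Property (F), $n_\times\geqslant5$ and $n_0\leqslant2$. So the probabilities that the three turns starting at a given slot admit $t$ add up to
\[\frac{n_++n_-+3n_0}{k}=\frac{k-n_\times+2n_0}{k}\leqslant1-\frac1k .\]
The same holds for the three turns ending at a given slot. Hence, for fixed $t$, the sum of the probabilities of the events whose path visits a given vertex at a given step is at most $4(1-1/k)^L$.

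Therefore the probabilities of the events which share a vertex with a given one, itself included, add up to at most $4^{k+1}L^2(1-1/k)^L$. For large $L$ this is less than $1/8$. Under this condition, the asymmetric Lov\'asz local lemma \cite[Lemma 5.1.1]{AS} applies with weights equal to twice the probabilities. So with positive probability none of the events occurs.
\end{proof}

\begin{prop}\label{prop:hyperbolic}
For the choices of Lemma \ref{lem:random}, the group $\pi_1(M)$ is hyperbolic.
\end{prop}

\begin{proof}
We use the singular CAT$(0)$ metric on $\w M$ which comes from the hyperbolic metric on $X$. The projection to $X$ lifts to a $1$-Lipschitz map $\pi\colon\w M\to\HH^3$. By the flat plane theorem \cite[Theorem III.H.1.5]{BH}, it is enough to rule out an isometrically embedded Euclidean plane $F\subset\w M$.

The singular set is a locally finite union of hyperbolic planes, so its intersection with $F$ is nowhere dense in $F$. Away from it, $F$ is locally a totally geodesic flat surface in $\HH^3\times\R$, and hence locally a product of a geodesic with $\R$. So every open subset of $F$ contains a horizontal segment at a nonzero level of some book. Such a level is a totally geodesic copy of $\HH^3$ which misses the singular set. The line of $F$ extending the segment therefore stays in that level.

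No two of these lines cross, since $F$ is nowhere horizontal. So they are parallel, and their images under $\pi$ are geodesics at bounded distance from one another. Thus they all project to one geodesic $\gamma\subset\HH^3$. These lines are dense in $F$. Hence every line of $F$ parallel to them is horizontal and projects isometrically onto $\gamma$, and the perpendicular lines are vertical geodesics.

Follow one vertical geodesic. It passes through infinitely many books, and it leaves each through a slot different from the one by which it entered. In a book of color $j$, the horizontal line at level $0$ is a limit of lines from both of these slots. So it lies in the part of the spine which the two slots share. This says that the turn admits the type of $\gamma$. We have found an infinite path admitting this type, contrary to Lemma \ref{lem:random}.
\end{proof}

\begin{rmk}
Suppose that all the slots between two consecutive layers joined books of one color to books of a second color, and that these two colors have intersecting walls. A plane over the line of intersection could then fold back and forth between the layers forever. This is why we do not simply stack the colors in a fixed order.
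\end{rmk}

\begin{proof}[The proof of Theorem \ref{thm:curve}]
Choose $M$ as in Lemma \ref{lem:random}. By Proposition \ref{prop:hyperbolic}, $G=\pi_1(M)$ is hyperbolic. By Lemma \ref{lem:npc}, $\partial G$ is the visual boundary of a $4$-dimensional Hadamard manifold, so it is a $3$-sphere.

The slots split $G$ as a graph of groups. The vertex groups are the groups of the books, and the edge groups are copies of $\Gamma$. They are quasiconvex, since books and slots are locally convex in $M$. Each edge group is closed under roots in the adjacent vertex groups. Give each edge the curve of Proposition \ref{prop:three}; this is unambiguous, because the slots are glued by the identity of $X$. Give each vertex the curve of Proposition \ref{prop:book}. Then Assumption \ref{assume:tree} holds, and Theorem \ref{thm:glue} provides a Peano curve for $G$. The last assertion follows from Lemma \ref{lem:basic}.
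\end{proof}

\section{Realizing the Anosov flow}\label{sec:flow}

Let $M$, $G$ and $e\colon S\to\partial G$ be as in Theorem \ref{thm:flow}. Fix $o\in\w M$. For $\xi\in\partial G=\partial\w M$, let $b_\xi$ be the Busemann function with $b_\xi(o)=0$. It is convex and of class $C^2$, and its first two derivatives are continuous on $\w M\times\partial G$ \cite{Esc}. Put $V(x,\xi)=-\nabla b_\xi(x)$, and let $\phi^\xi_t$ be the flow of $V(\cdot,\xi)$.

\subsection{Contraction along the leaves}
A \emph{leafwise field} is a $G$-invariant family $U(\cdot,\xi)$ of $C^1$ vector fields on $\w M$ such that $U$ and $\nabla U$ are continuous on $\w M\times\partial G$. It is \emph{contracting} if it has no zeros and the derivative of its flow contracts $T\w M/\R U$ at a uniform exponential rate.

\begin{prop}\label{prop:contract}
There are contracting leafwise fields arbitrarily close to $V$.
\end{prop}

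\begin{proof}
Call a unit vector $v\perp V(x,\xi)$ \emph{neutral} if $|D\phi^\xi_t(v)|=1$ for all $t\in\R$. We first find a leafwise field $Y$ with $\langle\nabla_vY,v\rangle<0$ for every neutral $v$.

Choose $R$ so that the translates of the ball $B=B(o,R)$ cover $\w M$. Asymptotic rays in a Gromov hyperbolic space eventually come uniformly close. So there is $D>0$ with the following property. For every $\rho>0$ there is $t_\rho>0$ such that
\[|b_\xi(x)|\leqslant R+1\quad\text{and}\quad d\big(\phi^\xi_{-t_\rho}x,\ \phi^\xi_{-t_\rho}B\big)\leqslant\rho+1\qquad\Longrightarrow\qquad d(x,o)\leqslant D .\]

By mollifying $\max\{0,\,1-d(\cdot,\phi^\xi_{-t_\rho}B)/\rho\}$, we get smooth functions $\beta_\xi\colon\w M\to[0,1]$ which depend continuously on $\xi$ in the $C^1$ topology. They satisfy $|d\beta_\xi|\leqslant2/\rho$, they are at least $1/2$ on $\phi^\xi_{-t_\rho}B$, and they vanish outside the $(\rho+1)$-neighborhood of this set. Let $\lambda\colon\R\to[0,1]$ be smooth, equal to $1$ on $[-R,R]$, and supported in $[-R-1,R+1]$. Define
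\[\psi(x,\xi)=\lambda(b_\xi(x))\,\beta_\xi(\phi^\xi_{-t_\rho}x),\qquad
Y(x,\xi)=-\sum_{g\in G}\psi(g^{-1}x,g^{-1}\xi)\,\nabla_x\, d(x,go)^2 .\]

The function $\psi(\cdot,\xi)$ is at least $1/2$ on $B$ and is supported within distance $D$ of $o$. So the number of terms which contribute at any point is bounded by a constant $C$ independent of $\rho$. The derivative of $\psi$ along a neutral vector is at most $2/\rho$ in absolute value. Since the curvature is nonpositive, $\Hess d(\cdot,go)^2\geqslant2$. Hence, for neutral $v$,
\[\langle\nabla_vY,v\rangle\leqslant-1+4CD/\rho .\]
We fix $\rho$ so large that the right side is negative.

Now put $U_\kappa=V+\kappa Y$ for small $\kappa>0$. Its flow induces a flow on the compact space of unit vectors $v\perp U_\kappa$, taken modulo $G$. The logarithmic growth rate of $v$ in $T\w M/\R U_\kappa$ is
\[a_\kappa(v)=\langle\nabla_vU_\kappa,v\rangle=-\Hess b_\xi(v,v)+\kappa\langle\nabla_vY,v\rangle .\]
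If $a_\kappa$ has negative integral for every invariant probability measure, then $U_\kappa$ is contracting.

Suppose instead that there are invariant probability measures $\mu_\kappa$ with $\int a_\kappa\,d\mu_\kappa\geqslant0$, for a sequence $\kappa\to0$. As $\Hess b_\xi\geqslant0$, this gives
\[0\leqslant\int\Hess b_\xi(v,v)\,d\mu_\kappa\leqslant\kappa\int\langle\nabla_vY,v\rangle\,d\mu_\kappa .\]
A weak limit $\mu$ is invariant under the flow induced by $V$. It satisfies $\int\Hess b_\xi(v,v)\,d\mu=0$ and $\int\langle\nabla_vY,v\rangle\,d\mu\geqslant0$. By the first relation, $a_0$ vanishes on the invariant set $\operatorname{supp}\mu$, so this set consists of neutral vectors. This contradicts the second relation.
\end{proof}

\subsection{Expansion across the leaves}
We parametrize $S$ by a conformal measure. The use of such a measure to smooth a codimension one foliation is familiar from \cite{Asa}. We obtain ours by Patterson's method.

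\begin{LEM}\label{lem:measure}
There are $\delta>0$ and a non-atomic probability measure $\nu$ of full support on $S$ such that the measures
\[d\nu_x(z)=\exp\big(-\delta\, b_{e(z)}(x)\big)\,d\nu(z),\qquad x\in\w M,\]
satisfy $h_*\nu_x=\nu_{hx}$ for all $h\in G$.
\end{LEM}

\begin{proof}
The series $Z(s)=\sum_g\exp(-s\,d(o,go))$ has a critical exponent $\delta>0$, at which it diverges \cite{Coo}. Let $\ell$ be a non-atomic probability measure on $S$. Let $\nu$ be a weak limit, as $s\searrow\delta$, of
\[Z(s)^{-1}\sum_{g\in G}\exp(-s\,d(o,go))\,g_*\ell .\]
Applying $h_*$ replaces $d(o,go)$ by $d(ho,go)$ in this sum.

Suppose that $go\to\xi$. Then $d(ho,go)-d(o,go)\to b_\xi(ho)$. Also $e_*\ell$ has no atoms, by Lemma \ref{lem:basic} (a), so $e_*g_*\ell$ converges to the point mass at $\xi$. Any finite set of terms contributes nothing in the limit. Hence $h_*\nu=\nu_{ho}$, and the cocycle identity for Busemann functions gives $h_*\nu_x=\nu_{hx}$.

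The total mass of $\nu_x$ is a continuous $G$-invariant function of $x$, so it is bounded. An atom at $z$ would make it unbounded along a ray towards $e(z)$. So $\nu$ has no atoms. Its support is invariant, and hence is all of $S$ by Lemma \ref{lem:basic} (c).
\end{proof}

\begin{proof}[The proof of Theorem \ref{thm:flow}]
Use $\nu$ as arc length on $S$. The Radon--Nikodym derivatives in Lemma \ref{lem:measure} are continuous and positive, so $G$ acts by $C^1$ diffeomorphisms. Thus $N$ is a closed $C^1$ manifold. It has a foliation $\mathcal F$ by the images of the sets $\w M\times\{z\}$, and the densities $\nu_x$ define a continuous norm on $TN/T\mathcal F$.

By Proposition \ref{prop:contract}, there is a contracting leafwise field $U$ with $db_\xi(U)<-1/2$. The formula $(x,z)\mapsto U(x,e(z))$ defines a vector field on $N$ tangent to $\mathcal F$. The transition maps between product charts have the form $(x,z)\mapsto(gx,gz)$, and they are smooth in $x$. So, using convolution and a partition of unity, we can approximate this field by a field $U'$ tangent to $\mathcal F$ which is jointly $C^1$ in these charts. We can make the approximation uniform in both the values and the leafwise derivatives.

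The flow of $U'$ is $C^1$. For a close approximation it still contracts $T\mathcal F/\R U'$ uniformly, since this can be checked at one fixed time. We also still have $db_{e(z)}(U')<-1/2$. Hence the time $t$ map expands $TN/T\mathcal F$ by at least $\exp(\delta t/2)$ for $t\geqslant0$.

The bundle $TN/\R U'$ thus has a uniformly contracted invariant subbundle, whose quotient is a uniformly expanded line bundle. By the graph transform it has a hyperbolic splitting. A nonsingular flow on a closed manifold with this property is Anosov. Its strong unstable bundle has rank one, and its weak stable foliation is $\mathcal F$.

Give $N$ a smooth structure compatible with its $C^1$ structure. By Hart's theorem \cite{Har}, every $C^1$ flow is $C^1$-conjugate to the flow of a $C^1$ vector field. Anosov vector fields form a $C^1$-open set, so a $C^\infty$ approximation of this field is Anosov, with the same dimensions of stable and unstable bundles.

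Suppose that this flow had a global cross section. The return map would be a codimension one Anosov diffeomorphism. By the Franks--Newhouse theorem \cite{Fr, New}, each component of the section would be a torus, and so $\pi_1(N)$ would be solvable. This is impossible, because $\pi_1(N)$ maps onto the non-elementary hyperbolic group $G$.
\end{proof}

Corollary \ref{cor:main} follows by applying Theorem \ref{thm:flow} to the manifold of Theorem \ref{thm:curve}.

\section{Further questions}\label{sec:questions}

\subsection{Higher dimensions}
Theorems \ref{thm:flow} and \ref{thm:glue} do not depend on the dimension. To repeat Section \ref{sec:four} with $M$ in place of $X$, one would need an analogue of Proposition \ref{prop:three}: a family of totally geodesic hypersurfaces which crosses every geodesic and whose curves are inscribed. The slots of $M$ have inscribed curves, but they are disjoint. We have not found a suitable larger family.

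\begin{que}
Does Verjovsky's conjecture fail in every dimension at least four?
\end{que}

\subsection{Constant curvature}
We have only shown that $M$ is nonpositively curved and has a hyperbolic fundamental group.

\begin{que}
Does some cocompact lattice in $\operatorname{Isom}(\HH^4)$ have a Peano curve?
\end{que}

\subsection{Back to dimension three}
Theorem \ref{thm:glue} also applies to $3$-manifolds, for example to the double of a component of $X_j^+$. The loops are inserted without regard to their positions in the $2$-sphere, so nothing in the construction prevents the curve from crossing itself. This suggests a variant of the questions at the end of \cite{BWZ}.

\begin{que}
If the fundamental group of a closed orientable hyperbolic $3$-manifold has a Peano curve, possibly with crossings, must the manifold carry a pseudo-Anosov flow?
\end{que}

\end{document}
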